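\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\T}{\mathbb T}
\newcommand{\bigO}{\mathcal O}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}
\title{Entanglement entropy of a ball for the massless scalar field\\ on Srednicki's radial lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large $R$ behavior of the vacuum entanglement entropy of a ball of radius $R$ in Srednicki's model of the free massless scalar field, with an error $\bigO(R^{-\delta})$. In three space dimensions we prove the area law that Srednicki observed numerically in 1993, and show that the next term is $-\frac1{90}\ln R$. In dimensions two and four we prove that the constant term is minus the free energy of the conformal scalar on a sphere. The coefficients $-\frac{16}{45}$ for the Maxwell field and $-\frac{61}{45}$ for linearized gravity follow as corollaries.
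\end{abstract}

\section{Introduction and statement of results}

The area law for entanglement entropy is a central theme of quantum field theory and many-body physics, see the reviews \cite{CH09,ECP}. It goes back to Bombelli, Koul, Lee and Sorkin \cite{BKLS} and to Srednicki \cite{Sre}, who found numerically that the entropy of a ball in the vacuum of a massless field grows like its surface. The subleading terms are expected to be universal. In this paper we prove the area law in Srednicki's model and obtain all terms of the expansion that do not tend to zero.

\medskip
The model is obtained by expanding the field on $\mathbb R^d$ in spherical harmonics and discretizing the radius. A harmonic of degree $\ell$ gives a chain of oscillators with Hamiltonian $\frac12(\|\pi\|^2+\langle\psi,K\psi\rangle)$, where $K$ is the tridiagonal matrix defined by
\begin{equation}\label{K}
\langle\psi,K\psi\rangle=\sum_{j\ge1}\Big(w_j(f_j-f_{j+1})^2+\mu j^{d-3}f_j^2\Big),\qquad \psi_j=j^{\frac{d-1}2}f_j,\qquad w_j=(j+\tfrac12)^{d-1}.
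\end{equation}
Here $\mu=\ell(\ell+d-2)=\nu^2-\nu_0^2$, with $\nu_0=\frac{d-2}2$ and $\nu=\nu_0+\ell$. The ball of radius $R=n+\frac12$ is $A=\{1,\dots,n\}$, and $B$ is its complement. Let
\begin{equation}\label{Y}
\Omega=K^{1/2},\qquad Y=\tfrac14\big((\Omega^{-1})_{AA}\,\Omega_{AA}-1\big).
\end{equation}
The entries of $\Omega^{-1}$ are finite by Lemma \ref{A1}. The matrix $Y$ is self-adjoint and nonnegative for the inner product $\langle\cdot,\Omega_{AA}\cdot\rangle$. Write its eigenvalues as $x_k(x_k+1)$ with $x_k\ge0$. The entropy of one mode and the entropy of the ball are \cite{Sre,CH09}
\begin{equation}\label{S}
S_\nu(R)=\sum_{k=1}^n\big((x_k+1)\ln(x_k+1)-x_k\ln x_k\big),\qquad S(R)=\sum_{\nu\in\nu_0+\mathbb N}g_\nu S_\nu(R),
\end{equation}
where $\mathbb N=\{0,1,\dots\}$. The multiplicities are $g_\nu=2,\,2\nu,\,\nu^2$ for $d=2,3,4$ respectively, except that $g_0=1$ for $d=2$. For fixed $R$, $S_\nu(R)$ is of order $\nu^{-4}\ln\nu$, so the series diverges for $d\ge5$. In \cite{Sre,LNST} the chains are first cut off at a large radius. By Lemma \ref{gas} and monotone convergence, removing that cutoff gives \eqref{S}.

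We prove the following.
\begin{itemize}
\item Theorem \ref{main} gives the expansion of $S(R)$ for $d=2,3,4$.
\item Theorems \ref{large} and \ref{small} give uniform asymptotics of $S_\nu(R)$ in two overlapping ranges of $\nu$.
\item Corollary \ref{cor} treats the Maxwell field and linearized gravity.
\end{itemize}

For $d=3$, Srednicki found $S(R)\approx0.30R^2$. Lohmayer, Neuberger, Schwimmer and Theisen \cite{LNST} refined the numerics to
\begin{equation}\label{num}
S(R)\approx0.295431\,R^2-0.01109\ln R-0.03537.
\end{equation}
This agrees with the coefficient $-\frac1{90}$ predicted from the conformal anomaly \cite{Sol,CH10}. For even $d$, Casini, Huerta and Myers \cite{CHM} argued that the constant term is minus the free energy on the sphere $\mathbb S^{d+1}$. These free energies are computed in \cite{KPS}, and the case $d=2$ was tested numerically in \cite{LM}. The closest analytic works are \cite{KP}, which treats the radial lattice by a perturbative inverse mass expansion, and \cite{HV}. In the latter, Huerta and van der Velde compute a regularized entropy for each mode of the continuum field, and recover the universal terms by summing with an exponential damping factor. Rigorous upper and lower bounds of the order of the area are known for gapped harmonic lattices \cite{PEDC,CEPD}; see \cite{CEP} for half-spaces in the massless case. To our knowledge, even the leading term of $S(R)$ had not been established rigorously.

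\medskip
For $m>0$, let $H_m$ be the tridiagonal matrix on a finite interval with diagonal entries $2+m^2$ and off-diagonal entries $-1$. Let $\cS_0(m)$ be the limit, as the length tends to infinity, of the entropy of the left half of this chain. The existence of the limit is part of Theorem \ref{large}. (An expression through elliptic integrals, which we do not need, is derived in \cite{PC}.) We also set
\begin{equation}\label{F}
W(x)=\frac{\sinh x-x}{8\sinh^3(x/2)},\qquad F(\nu)=\int_0^\infty\Big(e^{-\nu x}W(x)-\frac{e^{-x}}6\Big)\frac{dx}x .
\end{equation}
Since $W(x)=\frac16-\frac{x^2}{80}+\bigO(x^4)$, we have
\begin{equation}\label{Fas}
F(\nu)=-\frac16\ln\nu-\frac1{80\nu^2}+\bigO(\nu^{-4}),\qquad\nu\to\infty .
\end{equation}
Below, $C$, $c$ and $\delta$ are positive constants that may change from line to line.

\begin{theorem}[Entropy of the ball]\label{main}
There are $\delta>0$ and constants $b_3,b_4$ such that, as $R=n+\frac12\to\infty$,
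\begin{align*}
d=2:\quad S(R)&=2R\int_0^\infty\cS_0(m)\,dm-\Big(\frac{\ln2}8-\frac{3\zeta(3)}{16\pi^2}\Big)+\bigO(R^{-\delta}),\\
d=3:\quad S(R)&=2R^2\int_0^\infty m\,\cS_0(m)\,dm-\frac1{90}\ln R+b_3+\bigO(R^{-\delta}),\\
d=4:\quad S(R)&=R^3\int_0^\infty m^2\cS_0(m)\,dm+b_4R+\frac1{256}\Big(2\ln2+\frac{2\zeta(3)}{\pi^2}-\frac{15\zeta(5)}{\pi^4}\Big)+\bigO(R^{-\delta}).
\end{align*}
\end{theorem}

\begin{theorem}[Large angular momenta]\label{large}
Let $d\in\{2,3,4\}$. The function $\cS_0$ is well defined and smooth, and there is a smooth function $\cS_2$, depending on $d$, such that
\begin{equation}\label{largeeq}
S_\nu(R)=\cS_0\Big(\frac\nu R\Big)+\frac1{R^2}\cS_2\Big(\frac\nu R\Big)+\bigO\Big(\frac{\ln^C(\nu R)}{\nu^4}\Big)
\end{equation}
uniformly for $R\ge C$ and real $\nu\ge C$. For $j\in\{0,2\}$, $k\in\mathbb N$ and $m>0$,
\begin{equation}\label{symb}
|(m\partial_m)^k\cS_j(m)|\le C_k(1+|\ln m|)^{C_k}\,m^{-j}(1+m)^{j-4}.
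\end{equation}
\end{theorem}

\begin{theorem}[Small angular momenta]\label{small}
Let $d\in\{2,3,4\}$. There is a constant $b_0$ such that, uniformly for $\nu\in\nu_0+\mathbb N$,
\begin{equation}\label{smalleq}
S_\nu(R)=\frac16\ln R+b_0+F(\nu)+\bigO\big((1+\nu)^CR^{-\delta}\big).
\end{equation}
Moreover, as $m\to0$,
\begin{equation}\label{match}
\cS_0(m)=-\frac16\ln m+b_0+\bigO(m^\delta),\qquad m^2\cS_2(m)=-\frac1{80}+\bigO(m^\delta).
\end{equation}
\end{theorem}

\begin{remark}
The constant terms for $d=2,4$ are those predicted in \cite{CHM,KPS}, and $F$ is another form of the mode-dependent constant found in the continuum in \cite{HV}. The proof gives $b_4=\int_0^\infty m^2\cS_2(m)\,dm$. We do not have closed forms for $b_3$ and $b_4$, and we have not tried to optimize $\delta$.
\end{remark}

For $d=3$, the radial Hamiltonians of the Maxwell field are two copies of the scalar ones with $\ell\ge1$ \cite{CH16}, and those of linearized gravity are two copies with $\ell\ge2$ \cite{BC}. On the radial lattice their entropies are thus defined by $S^{\rm Max}=2(S-S_{1/2})$ and $S^{\rm grav}=2(S-S_{1/2}-3S_{3/2})$.

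\begin{corollary}\label{cor}
With $a_*=4\int_0^\infty m\,\cS_0(m)\,dm$ and certain constants $b',b''$,
\[
S^{\rm Max}(R)=a_*R^2-\frac{16}{45}\ln R+b'+\bigO(R^{-\delta}),\qquad S^{\rm grav}(R)=a_*R^2-\frac{61}{45}\ln R+b''+\bigO(R^{-\delta}).
\]
\end{corollary}
\begin{proof}
By Theorems \ref{main} and \ref{small}, the coefficients of $\ln R$ are $2(-\frac1{90}-\frac16)$ and $2(-\frac1{90}-\frac46)$.
\end{proof}

\textbf{Determinants.} Let $D(t)=\det(1+tY)$. We have $(x+1)\ln(x+1)-x\ln x=\int_0^1\ln(1+x/u)\,du$. Symmetrizing under $u\mapsto1-u$ gives
\begin{equation}\label{SD}
S_\nu(R)=\int_4^\infty\ln D(t)\,d\varrho(t),
\end{equation}
where $\varrho$ is the image of $\frac12du$ under $u\mapsto\frac1{u(1-u)}$. Its density is $\bigO(t^{-2})$ at infinity. Equivalently, $\varrho$ is the image of $\frac\pi4\cosh^{-2}(\pi b)\,db$, $b\in\mathbb R$, under $t=4\cosh^2\pi b$. Formula \eqref{SD} is a form of the twist field representation of \cite{CH09}.

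Let $G_\omega=(K+\omega^2)^{-1}$, which has positive entries. From $4Y=-(\Omega^{-1})_{AB}\Omega_{BA}$, $\Omega^{-1}=\frac2\pi\int_0^\infty G_\omega\,d\omega$ and $\Omega=\frac2\pi\int_0^\infty(1-\omega^2G_\omega)\,d\omega$ we get
\begin{equation}\label{YG}
Y=\frac1{\pi^2}\int_0^\infty\!\!\int_0^\infty\omega'^2\,(G_\omega)_{AB}(G_{\omega'})_{BA}\,d\omega\,d\omega' .
\end{equation}
We write $Y[K]$ and $D[K]$ when the matrix needs to be specified.

\medskip
\textbf{Related works.} By rotation invariance, $S(R)$ is a sum over angular momenta. In Section \ref{sec4} we split this sum into ranges, insert uniform asymptotics and apply the Euler--Maclaurin formula. This technique is used for determinants with rotation-invariant weights in \cite{Ch,CL}. There each summand is expressed through incomplete gamma functions, whereas here each summand involves an $n\times n$ determinant, whose asymptotics take up most of the paper. For large $\nu$ we use Fomin's identity \cite{Fo} to write $D(t)$ as a partition function with positive weights. For small $\nu$ we use a Wiener--Hopf type argument to show that ratios of determinants converge. Their limit is identified through the relation between twisted Laplacians and winding loops, for which see \cite{LJ}.

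\section{Proof of Theorem \ref{large}}

We begin with two general facts about $D$.

\begin{lemma}\label{polylog}
For the matrices \eqref{K} and $H_m$, we have $\ln D(t)\le C\ln^3(2+t\|\Omega\|\,\|(\Omega^{-1})_{AA}\|)$. In particular, for \eqref{K} with real $d\in[2,4]$, $\mu\ge0$ and $t\ge1$,
\begin{equation}\label{Lam}
0\le\ln D(t)\le C\Lambda^3,\qquad\Lambda:=\ln\big((2+\nu)tR\big).
\end{equation}
\end{lemma}
\begin{proof}
By Newman's theorem \cite{New}, for $k\ge5$ there is a rational function $r$ of degree at most $k$ with $|\sqrt\lambda-r(\lambda)|\le3\|\Omega\|e^{-\sqrt k}$ on $[0,\|K\|]$. With $E=\Omega-r(K)$,
\[
4Y=\big[(\Omega^{-1})_{AA}r(K)_{AA}-(\Omega^{-1}r(K))_{AA}\big]+\big[(\Omega^{-1})_{AA}E_{AA}-(\Omega^{-1}E)_{AA}\big].
\]
The first bracket vanishes on the kernel of $r(K)_{BA}$. It has rank at most $4k$, because a polynomial of degree $k$ in $K$ commutes with $1_A$ up to rank $2k$. Since $E$ is a function of $K$, the second bracket has norm at most $2\|E\|\,\|(\Omega^{-1})_{AA}\|$. The singular values of $Y$ therefore satisfy $\sigma_k\le C\|\Omega\|\,\|(\Omega^{-1})_{AA}\|e^{-c\sqrt k}$, and Weyl's inequality $D(t)\le\prod_k(1+t\sigma_k)$ gives the first claim. For \eqref{Lam}, use $\|\Omega\|\le C(1+\nu)$ and \eqref{gam}.
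\end{proof}

\begin{lemma}\label{gas}
Let $t>0$, and let $K$ be a positive definite tridiagonal matrix with negative off-diagonal entries on a finite interval $I=A\cup B$.
\begin{enumerate}
\item[(a)] Let $Z$ and $Z^+$ be symmetric and tridiagonal, with $Z$ complex, $|Z_{ij}|\le Z^+_{ij}$ and $K-Z^+>0$. Then $D[K-Z]$ is analytic in $Z$, and $|D[K-Z]-D[K]|\le D[K-Z^+]-D[K]$.
\item[(b)] $\ln D[K+\lambda]$ is convex and decreasing in $\lambda$ as long as $K+\lambda>0$.
\item[(c)] If $K'$ is the restriction of $K$ to a subinterval, then $0\le1-D[K']/D[K]\le t(\Tr Y[K]-\Tr Y[K'])$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the planar graph $I\times\mathbb N$ consider $\mathcal L=\varepsilon^2K\otimes1+1\otimes\Delta$, where $\Delta$ is tridiagonal with entries $(-1,2,-1)$. Let $\mathcal L'$ be the same matrix with $\Delta_{00}$ replaced by $1$. The blocks of $\mathcal L^{-1}$ and $\mathcal L'^{-1}$ on $I\times\{0\}$ are $z$ and $z(1-z)^{-1}$, where $z=1-\varepsilon\Omega+\bigO(\varepsilon^2)$ solves $z+z^{-1}=2+\varepsilon^2K$. Hence
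\[
Y=\lim_{\varepsilon\to0}Y_\varepsilon,\qquad Y_\varepsilon=\tfrac14\big(z(1-z)^{-1}\big)_{AB}\,z_{BA}.
\]
The same holds for $K-Z$. The numerical range of this matrix lies in the open right half-plane, which also gives the analyticity in (a).

The entries of $\mathcal L^{-1}$ and $\mathcal L'^{-1}$ are sums over walks. A walk receives the inverse of the diagonal entry at each visit to a vertex, and minus the off-diagonal entry at each step. Let $i_k<\dots<i_1<j_1<\dots<j_k$ be points of $I\times\{0\}$. Fomin's identity \cite[Section 6]{Fo} states that, for points so ordered on the outer face of a planar graph, the minor of the walk matrix with rows $i_l$ and columns $j_l$ is the total weight of the families of walks $\pi_l:i_l\to j_l$ in which $\pi_{l'}$ avoids the loop erasure of $\pi_l$ whenever $l<l'$.

Call a \emph{loop} a pair consisting of an $\mathcal L$-walk and an $\mathcal L'$-walk with the same endpoints $i\in A$, $j\in B$. Give it $t/4$ times the product of their weights, so that all loops together have weight $t\Tr Y_\varepsilon$. By the Cauchy--Binet formula, $\det(1+tY_\varepsilon)$ is the sum, over finite sets of pairwise compatible loops, of the product of their weights. Compatibility does not depend on the entries of $K$.

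Each weight is a power series in the entries of $Z$ with nonnegative coefficients, which gives (a). Each weight is log-convex and decreasing in $\lambda$, which gives (b). A set that is counted for $K$ but not for $K'$ contains a loop leaving the subinterval, and removing this loop leaves a compatible set. This gives (c). Now let $\varepsilon\to0$.
\end{proof}

Part (c) extends to the half-line matrix \eqref{K}. Indeed, along its restrictions to increasing intervals, $\Omega_{AA}$ converges by strong convergence and $(\Omega^{-1})_{AA}$ by monotone convergence. For the rest of this section, $K$ is given by \eqref{K}, $t\ge4$, and
\[
m=\frac\nu R,\qquad\bar m=\min(m,1),\qquad\Lambda_0=\ln\frac t{\bar m},\qquad\cB=\min\Big(\Lambda_0^3,\frac t{m^4}\Big).
\]
Let $K_M$ be the restriction of $K$ to $I_M=\{j:|j-R|\le M/\bar m\}$.

\begin{lemma}\label{trunc}
If $\bar mR\ge C$ and $1\le M\le\bar mR/4$, then
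\[
\Tr Y[K]\le C\bar m^{-C}m^{-4},\qquad\Tr Y[K]-\Tr Y[K_M]\le C\bar m^{-C}m^{-4}e^{-cM}.
\]
\end{lemma}
\begin{proof}
Since $K\ge\mu j^{-2}$, we have $G_\omega(i,j)\le C(m^2+\omega^2)^{-1}$ for $i,j\le2R$, and the same bound holds for $(K_{BB}+\omega^2)^{-1}$. The resolvent identity gives $G_\omega(n,n+1)\le C(m^2+\omega^2)^{-2}$.

Next, $K_{jj}=2+\mu j^{-2}+\bigO(j^{-2})$ and $K_{j,j+1}=-1+\bigO(j^{-2})$. For small $c$, the sequence $e^{-c\bar m(R-j)}$ is therefore a supersolution of $K$ on $A$, and $(R/j)^{c\bar mR}$ is one on $B$. Let $\xi_j$ equal the first on $A$ and the second on $B$. By the maximum principle,
\begin{equation}\label{barrier}
G_\omega(i,j)\le C(m^2+\omega^2)^{-2}\xi_i\xi_j,\qquad i\in A,\ j\in B .
\end{equation}
We have $\sum_j\xi_j^2\le C/\bar m$ and $\sum_{j\notin I_M}\xi_j^2\le Ce^{-cM}/\bar m$.

Let $G'_\omega$ be the resolvent of $K_M$ extended by zero, so that $0\le G'_\omega\le G_\omega$ entrywise. For $i,j\in I_M$, the difference $(G_\omega-G'_\omega)(i,j)$ is the sum of $G'_\omega(i,k)|K_{kk'}|G_\omega(k',j)$ over the two bonds $(k,k')$ leaving $I_M$. If $i\in A$ and $j\in B$, one of the two Green functions in each term is at most $C(m^2+\omega^2)^{-2}e^{-cM}$ by \eqref{barrier}, and the other is at most $Cm^{-2}$. In Hilbert--Schmidt norm, we conclude that
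\[
\|(G_\omega)_{AB}\|_2+e^{cM}\|(G_\omega-G'_\omega)_{AB}\|_2\le C\bar m^{-C}(m^2+\omega^2)^{-2}.
\]
Substituting this in \eqref{YG} proves the lemma.
\end{proof}

Put $h=1/R$ and index the sites by $x=j-R\in\mathbb Z+\frac12$. Then $K_M=J(m,h)$, where
\begin{gather*}
J_{xx}=\frac{(1+h(x+\frac12))^{d-1}+(1+h(x-\frac12))^{d-1}}{(1+hx)^{d-1}}+\frac{m^2-\nu_0^2h^2}{(1+hx)^2},\\
J_{x,x+1}=-\frac{(1+h(x+\frac12))^{d-1}}{\big((1+hx)(1+h(x+1))\big)^{(d-1)/2}} .
\end{gather*}
We now keep the index set $|x|\le M/\bar m$ fixed and let the two parameters be complex.

\begin{lemma}\label{analytic}
For $M\ge1$, the function $E_M(m',h)=\ln D[J(m',h)]$ is analytic, even in $h$ and bounded by $C\cB$ in the region $|m'-m|\le cm\Lambda_0^{-3}$, $|h|\le c\bar m/(M\Lambda_0^3)$.
\end{lemma}
\begin{proof}
For $H_m$, the block $(G_\omega)_{AB}$ has rank one and norm at most $(m^2+\omega^2)^{-2}$, so $\Tr Y[H_m]\le Cm^{-4}$. Together with Lemma \ref{polylog}, this gives $\ln D[H_m]\le\ln D[H_{m/\sqrt2}]\le C\cB$.

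In the stated region, the entries of $J(m',h)-H_m$ are bounded by $\theta m^2$ on the diagonal and by $\theta\bar m^2$ off it, where $\theta=Cc\Lambda_0^{-3}$. Let $Z^+$ be the matrix of these bounds. Then $H_m-Z^+=(1+\theta\bar m^2)H_{m''}$ with $m''^2\ge(1-4\theta)m^2$. Multiplying a matrix by a positive number does not change $D$. By Lemma \ref{gas}(b),
\[
\ln D[H_m-Z^+]-\ln D[H_m]\le8\theta\ln D[H_{m/\sqrt2}]\le C\theta\cB\le\tfrac14
\]
if $c$ is small. Lemma \ref{gas}(a) now gives $|D[J]/D[H_m]-1|\le\min(\frac12,C\cB)$, which proves the analyticity and the bound. The reflection $x\mapsto-x$ changes $h$ into $-h$ and exchanges $A$ and $B$. By transposition, this exchange preserves $D=\det(1-\frac t4(\Omega^{-1})_{AB}\Omega_{BA})$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{large}]
Let $E_{j,M}$ be the coefficient of $h^j$ in $E_M$. Suppose that $M\ge C_1\Lambda_0$ with $C_1$ large, and that $M\Lambda_0^3\le c\bar mR$. By Lemmas \ref{gas}(c), \ref{trunc} and \ref{analytic},
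\begin{equation}\label{EM}
\ln D[K]=E_{0,M}(m)+\frac{E_{2,M}(m)}{R^2}+\cB\cdot\bigO\Big(\Big(\frac{M\Lambda_0^3}{\bar mR}\Big)^4+e^{-cM}\Big).
\end{equation}
Since $\nu$ may be any real number, $m$ and $R$ are independent parameters here. Subtract \eqref{EM} for $M$ and for $M'\in[M,2M]$. Letting $R\to\infty$, and then choosing $\bar mR\asymp e^{cM/4}$, we obtain
\[
|E_{j,M}(m)-E_{j,M'}(m)|\le C\cB\,\bar m^{-j}e^{-c'M},\qquad j=0,2 .
\]
So $E_{j,M}$ converges to a limit $E_j$ as $M\to\infty$.

On the disk $|m'-m|\le cm\Lambda_0^{-3}$, the same differences are bounded by $C\cB(M\Lambda_0^3/\bar m)^j$ by Cauchy's estimate, and they are exponentially small in $M$ on the real diameter. By the two-constants theorem, they are exponentially small on the disk of half the radius. Summing over dyadic $M$ shows that $E_j$ is analytic there and bounded by $C\cB\Lambda_0^{4j}\bar m^{-j}$. Hence
\begin{equation}\label{Ej}
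|(m\partial_m)^kE_j|\le C_k\cB\Lambda_0^{4j+3k}\bar m^{-j}.
\end{equation}
Taking $M=C_1(\Lambda_0+\ln(\bar mR))$ in \eqref{EM} yields
\begin{equation}\label{Dlarge}
\ln D[K]=E_0+R^{-2}E_2+\bigO\big(\cB\Lambda^C(\bar mR)^{-4}\big).
\end{equation}
If this $M$ violates $M\Lambda_0^3\le c\bar mR$, then $\bar mR\le C\Lambda^4$. In that case \eqref{Dlarge} still holds, because each of its terms is $\bigO(\cB\Lambda^8)$ by \eqref{Lam}, Lemma \ref{trunc} and \eqref{Ej}.

Finally, integrate with respect to $\varrho$ and put $\cS_j=\int E_j\,d\varrho$. Since $E_{0,M}=\ln D[H_m]$, dominated convergence shows that this is the function $\cS_0$ defined in the introduction. We have $\int\cB\Lambda_0^k\,d\varrho\le C_k(1+|\ln m|)^{C_k}(1+m)^{-4}$ and $\bar mR(1+m)\ge\nu$. Thus \eqref{Ej} and \eqref{Dlarge} give \eqref{symb} and \eqref{largeeq}.
\end{proof}

\section{Proof of Theorem \ref{small}}

It is useful to let the dimension vary. Fix $\mu_0\in(0,1]$ and consider two parameters $p=(d,\mu)$ and $p'=(d',\mu')$ in
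\begin{equation}\label{adm}
[2,4]\times\big(\{0\}\cup[\mu_0,\infty)\big),
\end{equation}
with corresponding indices $\nu,\nu'\ge0$. Let $t\ge1$. Constants may depend on $\mu_0$. The letter $N$ denotes a quantity of the form $C((2+\nu+\nu')t\ln R)^C$. We call a quantity \emph{negligible} if it is at most $NR^{-c}$, and write $\approx$ for equality up to a negligible error. Our first goal is Lemma \ref{glue}. To prove it we may assume that $(2+\nu+\nu')t\ln R$ is less than any given small power of $R$, since otherwise that lemma follows from \eqref{Lam}.

We use the functions $\alpha,\beta,\gamma,L_\alpha,L_\beta,\varphi,\alpha_0$ and the vectors $u_\omega$ of Appendix \ref{app}. Set $s=\ln(\omega R)$ and $s'=\ln(\omega'R)$. The measure $\varphi\,ds=\min(e^{s/2},1,Re^{-s})\,ds$ has mass $\bigO(\ln R)$. With respect to this measure, define the integral operators
\[
k_1(s,s')=\frac1\pi L_\beta(\omega,\omega')\,\omega'^2\gamma(\omega'),\quad
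k_2(s,s')=\frac1\pi\frac{\omega}{\varphi(\omega)}L_\alpha(\omega,\omega')\frac{\omega'\gamma(\omega')}{\varphi(\omega')},\quad
\T=\begin{pmatrix}0&tk_1\\-k_2&0\end{pmatrix}.
\]

\begin{lemma}\label{inv}
We have $|\T(s,s')|\le N$ and $D(t)=\det_2(1+\T)$. Moreover, $\|(1+\T)^{-1}\|\le N$ on $L^2(\varphi\,ds)$ and on $L^\infty$.
\end{lemma}
\begin{proof}
Since $L_\beta$ decreases in $\omega$, we have $\omega'^2L_\beta(\omega,\omega')\le1-\beta(\omega')$, and so $k_1\le1/\pi$. Also $L_\alpha(\omega,\omega')\le\|u_\omega\|_1\alpha(\omega')$, so $k_2\le N$ by \eqref{gam} and \eqref{unorm}.

Let $\mathcal Uf=\frac1\pi\int u_\omega\gamma f\,d\omega$ and $(\mathcal Vx)(s)=\frac\omega\varphi\langle u_\omega,x\rangle$. Then $k_2=\mathcal{VU}$, and $Y=\mathcal Uk_1\mathcal V$ by \eqref{YG} and \eqref{rankone}. Hence $D=\det(1+tk_1k_2)=\det_2(1+\T)$ and
\[
(1+tk_1k_2)^{-1}=1-tk_1\mathcal V(1+tY)^{-1}\mathcal U .
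\]
Give $\mathbb C^A$ the inner product $\langle\cdot,\Omega_{AA}\cdot\rangle$. Then $\|(1+tY)^{-1}\|\le1$. By \eqref{gam}, \eqref{unorm} and $(\Omega_{AA})^{-1}\le(\Omega^{-1})_{AA}$, the operators $\mathcal U$ and $\mathcal V$ have norms at most $N$. This proves the bound on $L^2$. The bound on $L^\infty$ follows because the kernel is bounded.
\end{proof}

Let $\sigma=\eta\ln R$, where $\eta>0$ is small and fixed. A tilde refers to a second half-integer radius $\tilde R\in[R,3R]$, with $s=\ln(\omega\tilde R)$ and the same $\sigma$. We write $\T'$ for the operator with parameter $p'$, and we put
\[
\T_*(s)=\frac1{2\pi}\begin{pmatrix}0&t(1+e^{s})^{-1}\\-(1+e^{-s})^{-1}&0\end{pmatrix}.
\]

\begin{lemma}\label{zones}
The following hold uniformly in $s,s'$, and (a)--(d) also hold for the radius $\tilde R$.
\begin{enumerate}
\item[(a)] If $s'\ge\sigma$, then $\T(s,s')\approx\T'(s,s')$.
\item[(b)] If $s\ge2\sigma$ and $s'\le\min(s-\sigma,3\sigma)$, then $\T(s,s')\approx q(s)P_-(s')$, where only the lower left entry of $P_-$ is nonzero. The scalar function $q$ is bounded and independent of $p$, and $q(s)\approx1$ for $s\le7\sigma$.
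\item[(c)] If $s\le6\sigma$ and $s'\ge\max(s+\sigma,\sigma)$, then $\T(s,s')\approx P_+(s')$, where only the upper right entry of $P_+$ is nonzero.
\item[(d)] If $s,s'\in[\sigma,7\sigma]$, then $\T(s,s')\approx\T_*(s-s')$.
\item[(e)] If $s,s'\in[-\sigma,4\sigma]$, then $\T(s,s')\approx\tilde\T(s,s')$. If in addition $\nu=\nu'$, then $\T(s,s')\approx\T'(s,s')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The divided difference \eqref{loew} of $\alpha_0$ is $L_0=\frac{\alpha_0(\omega)\alpha_0(\omega')}{1-\alpha_0(\omega)\alpha_0(\omega')}$. We claim that
\begin{equation}\label{LL0}
L_\alpha/L_0\approx1\quad\text{and}\quad L_\beta/L_0\approx1\qquad\text{if }\max(s,s')\ge\sigma .
\end{equation}
Say $\omega'\ge\omega$, and let $\varepsilon=e^{-\sigma/2}$. By the spectral representation in \eqref{loew}, multiplying $\omega'$ by $1+\varepsilon$ changes each of the three kernels by a factor $1+\bigO(\varepsilon)$. So we may assume $\omega'\ge(1+\varepsilon)\omega$. Then $\alpha_0(\omega)-\alpha_0(\omega')\ge c\varepsilon\min(\omega',1)\alpha_0(\omega)$, and \eqref{hom} gives \eqref{LL0} with error $Ne^{-\sigma}/\varepsilon$. By \eqref{hom} we also have $\gamma(\omega')(1-\alpha_0(\omega')^2)\approx1$ for $s'\ge\sigma$.

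This proves (a). It also proves (d), since $\alpha_0=1-\omega+\bigO(\omega^2)$. In (b) and (c), the smaller of the two frequencies may be set to zero in $L_0$, with a negligible relative error. This gives the stated forms of the nonzero entries, with $q=\frac\omega\varphi\frac{\alpha_0}{1-\alpha_0}$. The other entries are negligible: by \eqref{gam}, we have $k_1\le C\omega'/\min(\omega,1)$ in (b) and $k_2\le C\max(\omega,R^{-1})/\min(\omega',1)$ in (c).

In (e), the kernels are products of powers of $z=e^s$ and $z'=e^{s'}$ with $\gamma/R$ and with $L_\alpha/R$ or $L_\beta/R$. As before, we may assume that $|s-s'|\ge R^{-\kappa/2}$, with $\kappa$ as in Lemma \ref{A2}. By that lemma, up to errors $NR^{C\eta-\kappa/2}$, the last three factors equal $1/(\mathfrak a+\mathfrak b)$ and the divided differences of $\mathfrak a$ and $\mathfrak b$ in the variable $z^2$. These depend only on $\nu,z,z'$. So (e) holds if $\eta$ is small.
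\end{proof}

\begin{lemma}\label{glue}
The quantity $\ln(D_{p'}/D_p)$ changes by a negligible amount when $R$ is replaced by $\tilde R$. If $\nu=\nu'$, it is itself negligible.
\end{lemma}
\begin{proof}
Let $|s''|\le\sigma$, and let $g$ be a column of $\T(\cdot,s'')$ or of $\T'(\cdot,s'')$. Put $f=(1+\T)^{-1}g$, so that $|f|\le N$.

\emph{Step 1: $f\approx0$ on $[3\sigma,5\sigma]$.} The function $f_*=\varphi f+\T_**(\varphi f)$ is bounded by $N$ on $\mathbb R$. For $s\in[2\sigma,6\sigma]$,
\[
f_*(s)=g(s)+\int\big(\T_*(s-s')-\T(s,s')\big)f(s')\varphi\,ds' .
\]
By Lemma \ref{zones}(b)--(d), the right-hand side is independent of $s$ up to a negligible error. For $\xi\ne0$, the Fourier transform of $\T_*$ is $\frac i{2\sinh\pi\xi}\big(\begin{smallmatrix}0&t\\1&0\end{smallmatrix}\big)$, and
\[
(1+\hat\T_*(\xi))^{-1}=\frac{2\sinh\pi\xi}{4\sinh^2\pi\xi+t}\begin{pmatrix}2\sinh\pi\xi&-it\\-i&2\sinh\pi\xi\end{pmatrix}.
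\]
This matrix is analytic in a strip $|\mathrm{Im}\,\xi|\le c$ independent of $t\ge1$, and tends exponentially to the identity. It is therefore the Fourier transform of $\mathcal G=\delta_0+\mathcal G_1$ with $|\mathcal G_1(s)|\le Ne^{-c|s|}$. It vanishes at $\xi=0$. So convolution with $\mathcal G$ annihilates constants, and the Dirac mass of $\hat\T_*$ at $0$ does not affect the identity $\mathcal G*(\delta_0+\T_*)=\delta_0$. Thus $\varphi f=\mathcal G*f_*$, which is negligible on $[3\sigma,5\sigma]$.

\emph{Step 2: localization.} Let $f^-=f1_{s\le3\sigma}$ and $f^+=f1_{s\ge5\sigma}$. At $s=4\sigma$, the equation for $f$ reads
\[
(\T f^--g)(4\sigma)+(\T f^+)(4\sigma)\approx0 .
\]
The first vector has a negligible first component by (b), and the second has a negligible second component by (c). Hence both vectors are negligible. By (c), $\T f^+$ is then negligible for all $s\le4\sigma$, so that $(1+\T)f^-\approx g$ there.

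Now consider $(1+\tilde\T)f^--\tilde g$. The measures for $R$ and $\tilde R$ agree on $s\le4\sigma$, and the set $s<-\sigma$ has negligible measure. By (e), this function is negligible on $[-\sigma,4\sigma]$. By (b), for $s\ge4\sigma$ it equals $\tilde q(s)$ times its value at $4\sigma$, up to a negligible error. It is thus negligible in $L^2(\tilde\varphi\,ds)$, and Lemma \ref{inv} gives
\begin{equation}\label{loc}
(1+\tilde\T)^{-1}\tilde g\approx f^-\qquad\text{in }L^2(\tilde\varphi\,ds).
\end{equation}
This includes the case $\tilde R=R$.

\emph{Step 3: determinants.} Let $Q=(1+\T)^{-1}(\T'-\T)$. By the product formula for $\det_2$ \cite[Chapter 9]{Si},
\[
D_{p'}/D_p={\det}_2(1+Q)\,e^{-\Tr\T Q}.
\]
Let $Q^-$ be the restriction of the kernel $Q(s,s'')$ to $s\le3\sigma$, $|s''|\le\sigma$. By (a) and \eqref{loc}, both $Q-Q^-$ and $\tilde Q-Q^-$ have negligible Hilbert--Schmidt norm. By (e), $\Tr\T Q^-\approx\Tr\tilde\T Q^-$. By Lemma \ref{inv}, the norms $\|Q\|_2$ and $\|(1+Q)^{-1}\|$ are at most $N$, and likewise for $\tilde Q$. Hence a negligible change of $Q$ or $\tilde Q$ changes $\ln\det_2$ negligibly. This proves the first claim. If $\nu=\nu'$, then $\|\T'-\T\|_2$ is negligible by (a), (b) and (e), which proves the second.
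\end{proof}

Apply Lemma \ref{glue} to the radii $R,3R,9R,\dots$, and recall that $\mu_0$ is arbitrary. We obtain a function $\Phi(\nu,t)$, $\nu\ge0$, defined up to an additive function of $t$, such that
\begin{equation}\label{Phi}
\ln D_p(t)-\ln D_{p'}(t)=\Phi(\nu,t)-\Phi(\nu',t)+\bigO(NR^{-c}).
\end{equation}
It is continuous at $\nu=0$. Indeed, \eqref{Phi} is uniform for $p=(d,0)$, $d\in[2,4]$, where $\nu=\frac{d-2}2$. For fixed $R$, $D_{(d,0)}$ is continuous in $d$, by \eqref{gam} and dominated convergence.

\begin{lemma}\label{ident}
Let $t=4\sin^2\pi a\ge1$ with $0<\mathrm{Re}\,a<1$. For $\nu,\nu'\ge0$,
\[
\Phi(\nu,t)-\Phi(\nu',t)=\int_0^\infty\big(e^{-\nu x}-e^{-\nu'x}\big)W_a(x)\frac{dx}x,\qquad W_a(x)=\frac{\cosh\frac x2-\cosh((a-\frac12)x)}{2\sinh^2\frac x2}.
\]
\end{lemma}
\begin{proof}
By continuity we may assume $\nu,\nu'>0$, and we take $d=d'=2$. The left-hand side of \eqref{Phi} is analytic in the strip $0<\mathrm{Re}\,a<1$, and it is $\bigO(\ln^3R)$ on compact subsets by \eqref{Lam}. Its increment from $R$ to $3R$ is $\bigO(R^{-c})$ for $a\in[\frac14,\frac12]$. By the two-constants theorem, it converges locally uniformly in the strip along the radii $3^kR$. It is therefore enough to treat real $a$.

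\emph{Step 1: winding loops.} First restrict $K$ to a finite interval. Let $U=e^{2\pi ia}1_A+1_B$. The matrix $\Omega+U\Omega U^*$ is obtained from $2\Omega$ by multiplying the off-diagonal blocks by $e^{\pm\pi ia}\cos\pi a$. Schur's formula gives
\[
D=\det(\Omega+U\Omega U^*)/\det(2\Omega).
\]
Let $G^a$ be the Green function on $\mathbb R$ of the operator that equals $-\partial_\tau^2+K$ for $\tau>0$ and $-\partial_\tau^2+UKU^*$ for $\tau<0$. For $\tau>0$,
\[
(G^a-G^0)(\tau,\tau)=e^{-\tau\Omega}\big[(\Omega+U\Omega U^*)^{-1}-(2\Omega)^{-1}\big]e^{-\tau\Omega},
\]
and for $\tau<0$ the roles of $\Omega$ and $U\Omega U^*$ are exchanged. Since $\partial_\nu\Omega=\int_0^\infty e^{-\tau\Omega}(\partial_\nu K)e^{-\tau\Omega}d\tau$, we get
\begin{equation}\label{dnu}
-\partial_\nu\ln D=2\nu\sum_j\frac{\rho_j}{j^2},\qquad\rho_j=\int_{\mathbb R}(G^0-G^a)_{jj}(\tau,\tau)\,d\tau .
\end{equation}
By the Feynman--Kac formula,
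\begin{equation}\label{FK}
\rho_j=\int_0^\infty\frac{dT}{\sqrt{4\pi T}}\int\mathfrak m_j^T(dX)\ \mathbb E\int_{\mathbb R}(1-\cos2\pi a\mathsf w_\tau)\,d\tau .
\end{equation}
Here $\mathfrak m_j^T$ is the positive measure, of mass $e^{-TK}(j,j)$, on paths from $j$ to $j$ of duration $T$. It is the law of the walk that jumps at rate one in each direction, restricted to such paths and weighted by $|K_{i,i+1}|$ for each jump and by $\exp(-\int(K_{XX}-2))$. The expectation is over a Brownian bridge $X'$ of duration $T$ with generator $\partial_\tau^2$, and $\mathsf w_\tau$ is the winding number of $(X,\tau+X')$ around $(R,0)$. The integrand is nonnegative. By monotone convergence, \eqref{dnu} and \eqref{FK}, integrated in $\nu$, also hold on the half-line.

\emph{Step 2: the limit $R\to\infty$.} Let $\nu$ lie in a compact subset of $(0,\infty)$. The expectation in \eqref{FK} is at most $C\sqrt T$, and it vanishes unless $X$ visits $n$. The paths that visit a site $k$ contribute at most $CG_0(j,k)^2/G_0(k,k)$ to $\rho_j$, where $G_0=K^{-1}$. This ratio equals $G_0(j,j)$ times the product of $\alpha(0)\beta(0)$ over all cuts between $j$ and $k$. The proof of \eqref{gam}, with the potential $\nu^2/j^2$ on $R<j\le2R$ in place of $\omega^2$, gives $1-\beta(0)\ge c/R$ for the cut at any radius $R$. Hence
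\[
\frac{G_0(j,k)^2}{G_0(k,k)}\le Cj\Big(\frac{\min(j,k)}{\max(j,k)}\Big)^c .
\]
So \eqref{dnu} is bounded uniformly in $R$, and the paths that leave $[\varepsilon R,R/\varepsilon]$ contribute $\bigO(\varepsilon^c)$. For fixed $\varepsilon$, the remaining paths have $\mathfrak m_j^T$-mass at most $CT^{-1/2}e^{-cT/R^2}$: for $T\le R^2$ compare with the free walk, and for larger $T$ use $K\ge\nu^2\varepsilon^2/R^2$ on this interval. Thus, up to an arbitrarily small error, we may also restrict $T/R^2$ to a compact subset of $(0,\infty)$.

On this range we apply the local limit theorem and the invariance principle for bridges, with space rescaled by $R$ and duration by $R^2$. We have $K_{ii}=2+\nu^2i^{-2}$ and $|K_{i,i+1}|=1+\frac18i^{-2}+\bigO(i^{-3})$. The weight of a path is at most $C\exp(C\,\#\{\text{jumps}\}/R^2)$, so it is uniformly integrable. By the law of large numbers for the jumps, it converges to $\exp(-(\nu^2-\frac14)\int r^{-2})$. The winding number is continuous at every loop that misses the given point, and a Brownian loop almost surely misses it. Therefore \eqref{dnu} converges boundedly, and
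\[
-\partial_\nu\Phi=2\nu\int_0^\infty\!\!\int_{\mathbb R}\rho(r+i\tau)\frac{d\tau\,dr}{r^2},\qquad
\rho(z)=\int_0^\infty\frac{dT}{4\pi T}\,\mathbb E^T_z\Big[(1-\cos2\pi a\mathsf w)e^{-(\nu^2-\frac14)\int r^{-2}}\Big].
\]
The expectation is over planar Brownian loops at $z$, killed on $r=0$, and $\mathsf w$ is the winding number around $1$.

\emph{Step 3: the continuum integral.} Put $e^{-y+i\vartheta}=\frac{z-1}{z+1}$, so that $|dz|^2/r^2=(dy^2+d\vartheta^2)/\sinh^2y$. The measure on Brownian loops rooted at a point is conformally invariant \cite[Chapter 5]{La}. Let $H$ be the Friedrichs extension of $-\partial_y^2+(\nu^2-\frac14)\sinh^{-2}y$ on $y>0$. Lifting the loops to $\vartheta\in\mathbb R$ gives
\begin{equation}\label{wind}
-\partial_\nu\Phi=2\pi\sum_{\mathsf w\ne0}(1-\cos2\pi a\mathsf w)\,\Xi(2\pi\mathsf w),\qquad
\Xi(\vartheta)=2\nu\int_0^\infty\frac{e^{-|\vartheta|\sqrt H}}{2\sqrt H}(y,y)\frac{dy}{\sinh^2y}.
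\end{equation}
For $k\ge0$ we have $(H+k^2)^{-1}(y,y)=f\phi/\mathcal W$. Here $\phi\sim y^{\nu+1/2}$ is the solution regular at $0$, $\mathcal W=f\phi'-f'\phi$, and
\[
f(y)=e^{-ky}\,{}_2F_1\big(\tfrac12+\nu,\tfrac12-\nu;1+k;(1-e^{2y})^{-1}\big).
\]
The behavior of ${}_2F_1$ at infinity gives $\mathcal W=c_1(\nu)\Gamma(1+k)/\Gamma(\frac12+\nu+k)$. Integrating the identity $(f\partial_\nu\phi'-f'\partial_\nu\phi)'=2\nu f\phi/\sinh^2y$, we find
\[
2\nu\int_\varepsilon^\infty\frac{f\phi}{\mathcal W}\frac{dy}{\sinh^2y}=\partial_\nu\ln\mathcal W-\ln\varepsilon-\frac1{2\nu}+o(1),\qquad\varepsilon\to0 .
\]
Subtract this from the same formula with $k=0$. With $\Psi=\Gamma'/\Gamma$, Tonelli's theorem gives
\[
\int_{\mathbb R}(1-\cos k\vartheta)\,\Xi(\vartheta)\,d\vartheta=\Psi(\tfrac12+\nu+k)-\Psi(\tfrac12+\nu)=\int_0^\infty\frac{e^{-\nu x}(1-e^{-kx})}{2\sinh(x/2)}\,dx .
\]
By uniqueness in the L\'evy--Khintchine formula, and since $\Xi$ is monotone in $|\vartheta|$,
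\[
\Xi(\vartheta)=\int_0^\infty\frac{e^{-\nu x}}{2\sinh(x/2)}\,\frac{x\,dx}{\pi(x^2+\vartheta^2)},\qquad\vartheta\ne0 .
\]
Insert this in \eqref{wind} and use $\sum_{\mathsf w\in\mathbb Z}\frac{2x\cos2\pi a\mathsf w}{x^2+4\pi^2\mathsf w^2}=\frac{\cosh((a-1/2)x)}{\sinh(x/2)}$, valid for $0\le a\le1$. The result is $-\partial_\nu\Phi=\int_0^\infty e^{-\nu x}W_a(x)\,dx$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{small}]
Take $d=d'$, $\nu,\nu'\in\nu_0+\mathbb N$ and $\mu_0=1$. We integrate \eqref{Phi} with respect to $\varrho$, so that $a=\frac12+ib$. For $t$ larger than a small power of $R$, we use instead \eqref{Lam} and the bound $|\Phi(\nu,t)-\Phi(\nu',t)|\le C(1+b^2)|\nu-\nu'|$. Since $\int\cos(bx)\,d\varrho=\frac x{4\sinh(x/2)}$, we have $\int W_a\,d\varrho=W$. Taking $\nu'=\nu_0$, we obtain numbers $e(R)$ such that
\begin{equation}\label{eR}
S_\nu(R)=\tfrac16\ln R+e(R)+F(\nu)+\bigO\big((1+\nu)^CR^{-\delta}\big).
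\end{equation}

Let $f_0(m)=\cS_0(m)+\frac16\ln m$ and $f_2(m)=m^2\cS_2(m)+\frac1{80}$. Compare \eqref{eR} with \eqref{largeeq} and \eqref{Fas}. For a small $\eta>0$,
\begin{equation}\label{overlap}
f_0(\nu/R)+\nu^{-2}f_2(\nu/R)=e(R)+\bigO(\nu^{-4}\ln^CR),\qquad C\le\nu\le R^\eta .
\end{equation}
By \eqref{symb}, the functions $mf_0'$, $f_2$ and $mf_2'$ are $\bigO(|\ln m|^C)$ as $m\to0$. Hence $f_0(m)=e(R)+\bigO(R^{-\eta/2})$ for all real $m\in[\frac14R^{\eta-1},R^{\eta-1}]$. The intervals for $R$ and for $\tilde R\in[R,3R]$ overlap. It follows that $e(R)=b_0+\bigO(R^{-\eta/2})$ and $f_0(m)=b_0+\bigO(m^{\eta/2})$ for some $b_0$. Now \eqref{overlap} with $\nu\asymp R^{\eta/8}$ gives $f_2(\nu/R)=\bigO(R^{-\eta/8})$. The bound on $mf_2'$ extends this to $f_2(m)=\bigO(m^\delta)$ for all small $m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For real $\nu>0$, let $g(\nu)=2,\,2\nu,\,\nu^2$ for $d=2,3,4$. Put $F_*(\nu)=-\frac16\ln\nu$ for $d=2,3$, and $F_*(\nu)=-\frac16\ln\nu-\frac1{80}\nu^{-2}$ for $d=4$. Define
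\[
P_T=\sum_\nu g_\nu\chi(\tfrac\nu T)-\int_0^\infty g(\nu)\chi(\tfrac\nu T)\,d\nu,\qquad
Q_T=\sum_\nu g_\nu\chi(\tfrac\nu T)F(\nu)-\int_0^\infty g(\nu)\chi(\tfrac\nu T)F_*(\nu)\,d\nu .
\]
We use the Euler--Maclaurin formula in the following form. If $f$ is smooth, vanishes near $(-\infty,0]$ and is integrable together with its derivatives, then
\begin{equation}\label{EMf}
\sum_{\nu\in\nu_0+\mathbb Z}f(\nu)-\int f=-\frac1{24}\int B_4(\{\nu-\nu_0\})f^{(4)}(\nu)\,d\nu ,
\end{equation}
where $B_4$ is the fourth Bernoulli polynomial.

\begin{lemma}\label{PQ}
As $T\to\infty$, the following hold up to errors $\bigO(T^{-1/2})$. For $d=3$, $P_T=\frac1{12}$ and $Q_T=-\frac1{40}\ln T+\mathrm{const}$. For $d=2,4$, $P_T=0$ and $Q_T=C_d$, where
\[
C_2=-\frac{\ln2}8+\frac{3\zeta(3)}{16\pi^2},\qquad C_4=\frac1{256}\Big(2\ln2+\frac{2\zeta(3)}{\pi^2}-\frac{15\zeta(5)}{\pi^4}\Big).
\]
\end{lemma}
\begin{proof}
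Remove a fixed neighborhood of $\nu=0$ with a smooth cutoff, and apply \eqref{EMf} to $g\chi(\cdot/T)$ and $gF_*\chi(\cdot/T)$. Their fourth derivatives are $\bigO(\nu^{-2}\ln\nu)$ at infinity, uniformly in $T$. So the differences between sums and integrals converge, at the rate $T^{-1}\ln T$. By \eqref{Fas}, $g(F-F_*)$ is $\bigO(\nu^{-2})$ for $d=2,4$, and it is $-\frac1{40\nu}+\bigO(\nu^{-3})$ for $d=3$. This proves the lemma except for the values of the limits.

By dominated convergence, the limits of $P_T$, and of $Q_T$ for even $d$, do not change if $\chi(\nu/T)$ is replaced by $e^{-\varepsilon\nu}$ with $\varepsilon\to0$. We have
\[
Z(x):=\sum_\nu g_\nu e^{-\nu x}=\frac{\sinh x}{2^{d-1}\sinh^d(x/2)},\qquad\int_0^\infty g(\nu)e^{-\nu x}d\nu=2x^{1-d}.
\]
The difference $Z_0(x)=Z(x)-2x^{1-d}$ is analytic at $0$. The limit of $P_T$ is $Z_0(0)$, which is $\frac1{12}$ for $d=3$ and $0$ for $d=2,4$.

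Let $d$ be even. Then $F_*$ is given by \eqref{F} with $W$ replaced by $W_*=\frac16$ for $d=2$, and by $W_*=\frac16-\frac{x^2}{80}$ for $d=4$. Hence
\begin{align*}
\lim_{T\to\infty}Q_T&=\lim_{\varepsilon\to0}\int_0^\infty\Big(Z_0(x+\varepsilon)W(x)-Z_0(\varepsilon)\frac{e^{-x}}6+\frac{2(W(x)-W_*(x))}{(x+\varepsilon)^{d-1}}\Big)\frac{dx}x\\
&=\int_0^\infty\big(Z(x)W(x)-2x^{1-d}W_*(x)\big)\frac{dx}x .
\end{align*}
The last integrand is even and analytic for $|\mathrm{Im}\,x|<2\pi$. So the integral is half of the integral over $\mathbb R+i$, where the pure powers of $x$ integrate to zero. Moreover,
\[
\frac{Z(x)W(x)}x=\frac{\cosh^2(x/2)}{2^dx\sinh^{d+1}(x/2)}-\frac{\cosh(x/2)}{2^{d+1}\sinh^{d+2}(x/2)} .
\]
The second term is a total derivative. The first is the known character integrand of the sphere partition function \cite{ADLS}. Thus the limit is $2^{-d}(J_{d+1}+J_{d-1})$, where $J_k=\frac12\int_{\mathbb R+i/2}\frac{dy}{y\sinh^ky}$. Summing the residues at $y=i\pi,2i\pi,\dots$ gives
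\[
J_1=-\ln2,\qquad J_3=\frac{\ln2}2+\frac{3\zeta(3)}{4\pi^2},\qquad J_5=-\frac{3\ln2}8-\frac{5\zeta(3)}{8\pi^2}-\frac{15\zeta(5)}{16\pi^4},
\]
and these yield $C_2$ and $C_4$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $T=R^\eta$ with $\eta>0$ small, and split the sum as
\[
S(R)=\Sigma_1+\Sigma_2,\qquad\Sigma_1=\sum_\nu g_\nu\chi(\tfrac\nu T)S_\nu(R),\qquad\Sigma_2=\sum_\nu g_\nu\big(1-\chi(\tfrac\nu T)\big)S_\nu(R).
\]
By Theorem \ref{small},
\[
\Sigma_1=\sum_\nu g_\nu\chi(\tfrac\nu T)\big(\tfrac16\ln R+b_0+F(\nu)\big)+\bigO(T^CR^{-\delta}).
\]
In $\Sigma_2$ we insert \eqref{largeeq} and apply \eqref{EMf}. By \eqref{symb}, both steps cause an error $\bigO(\int_T^\infty\nu^{d-6}\ln^C(\nu R)\,d\nu)$. Therefore
\[
\Sigma_2=\int_0^\infty g(\nu)\big(1-\chi(\tfrac\nu T)\big)\Big(\cS_0(\tfrac\nu R)+R^{-2}\cS_2(\tfrac\nu R)\Big)d\nu+\bigO(T^{-1/2}).
\]
For $\nu\le2T$ we may replace $\cS_0$ and $\cS_2$ by their expansions \eqref{match}, with an error $\bigO(T^CR^{-\delta})$. If $\eta$ is small enough, adding the two parts gives
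\[
S(R)=R^{d-1}\int_0^\infty g(m)\cS_0(m)\,dm+\big(\tfrac16\ln R+b_0\big)P_T+Q_T+X_d+\bigO(R^{-\delta}),
\]
where $X_d$ is the remaining contribution of $\cS_2$. We have $X_2=\bigO(T^{-1/2})$ and $X_4=R\int_0^\infty m^2\cS_2(m)\,dm$. By \eqref{match},
\[
X_3=2\int_0^\infty\big(1-\chi(\tfrac{mR}T)\big)\,m\,\cS_2(m)\,dm=-\frac1{40}\ln\frac RT+\mathrm{const}+\bigO(R^{-\delta}).
\]
It remains to substitute Lemma \ref{PQ}. For $d=2,4$ this gives the stated formulas. For $d=3$ the terms in $\ln T$ cancel, and the coefficient of $\ln R$ is $\frac1{72}-\frac1{40}=-\frac1{90}$.
\end{proof}

\appendix
\section{Uniform asymptotics of the Weyl functions}\label{app}

Here $d\in[2,4]$, $\mu\ge0$, and $N$ denotes $C((2+\nu)\ln(2R))^C$. With $w_0=0$, the equation $(K+\omega^2)\psi=0$ reads
\[
(\mathcal Kf)_j:=w_j(f_j-f_{j+1})+w_{j-1}(f_j-f_{j-1})+j^{d-1}(\omega^2+\mu j^{-2})f_j=0 .
\]
For $\omega>0$, let $f^{\rm in}$ be the positive increasing solution for $j\ge1$, and let $f^{\rm out}$ be the positive, decreasing and exponentially decaying solution for $j\ge2$. Normalize them by $f^{\rm in}_{n+1}=f^{\rm out}_n=1$, and define
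\begin{gather*}
\alpha(\omega)=f^{\rm in}_n,\qquad\beta(\omega)=f^{\rm out}_{n+1},\qquad\gamma=(1-\alpha\beta)^{-1},\\
u_\omega(j)=(j/R)^{\frac{d-1}2}f^{\rm in}_j\quad(j\in A),\qquad v_\omega(j)=(j/R)^{\frac{d-1}2}f^{\rm out}_j\quad(j\in B).
\end{gather*}
The Wronskian formula for the Green function and Green's identity give
\begin{equation}\label{rankone}
(G_\omega)_{AB}=\gamma(\omega)\,u_\omega v_\omega^{\mathsf T},\qquad\langle u_\omega,u_{\omega'}\rangle=L_\alpha(\omega,\omega'),\qquad\langle v_\omega,v_{\omega'}\rangle=L_\beta(\omega,\omega'),
\end{equation}
where
\begin{equation}\label{loew}
L_\alpha(\omega,\omega'):=\frac{\alpha(\omega)-\alpha(\omega')}{\omega'^2-\omega^2}=\int\frac{d\mathfrak s_A(\lambda)}{(\lambda+\omega^2)(\lambda+\omega'^2)},
\end{equation}
and similarly for $\beta$. The measure $\mathfrak s_A$ is positive, because $u_\omega$ is a multiple of $(K_{AA}+\omega^2)^{-1}e_n$ with a factor independent of $\omega$. Finally, let
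\[
\varphi(\omega)=\min\big((\omega R)^{1/2},1,\omega^{-1}\big),\qquad\alpha_0(\omega)=e^{-\theta},\quad\text{where }\omega=2\sinh\tfrac\theta2 .
\]

For a positive trial sequence $y$, Green's identity and the monotonicity of $f^{\rm in}$ and $f^{\rm out}$ give
\begin{equation}\label{trial}
\Big|\frac1\alpha-\frac{y_{n+1}}{y_n}\Big|\le\sum_{j\le n}\frac{|(\mathcal Ky)_j|}{w_ny_n},\qquad
\Big|\frac1\beta-\frac{y_n}{y_{n+1}}\Big|\le\sum_{j>n}\frac{|(\mathcal Ky)_j|}{w_ny_{n+1}},
\end{equation}
provided in the second case that $y$ decays exponentially.

\begin{lemma}\label{A1}
Uniformly for $\omega>0$,
\begin{gather}
\alpha,\beta\le\frac1{1+c\omega^2},\qquad\gamma\le C(1+\omega^2)\frac\varphi\omega,\qquad(\Omega^{-1})_{jj}\le C\ln(j+1),\label{gam}\\
|\alpha/\alpha_0-1|+|\beta/\alpha_0-1|\le N/R,\label{hom}\\
\|u_\omega\|_1+\langle u_\omega,\Omega^{-1}u_\omega\rangle^{1/2}\le N\frac\varphi\omega,\qquad\langle u_\omega,\Omega u_\omega\rangle^{1/2}\le\frac N{1+\omega^2}.\label{unorm}
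\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from the equations at $j=n$ and $j=n+1$. It gives the second for $\omega\ge1$. Let $\omega\le1$ and $f=f^{\rm out}/\beta$. Summation by parts and $d\ge2$ give
\[
\frac1\beta-1\ge\sum_{j>n}\frac jR\big((f_j-f_{j+1})^2+\omega^2f_j^2\big).
\]
If $f_j\ge\frac12$ for $n<j\le n+1+\omega^{-1}$, the sum is at least $c(\omega+R^{-1})$. Otherwise it is at least $c/(R\ln(1+\frac2{\omega R}))$, by the Cauchy--Schwarz inequality. In both cases it is at least $c\omega/\varphi$, which bounds $\gamma$. Since $G_\omega(n,n)\le\alpha\gamma\le C\varphi/\omega$ and $n$ is arbitrary, integration over $\omega$ completes the proof of \eqref{gam}.

For $y_j=e^{\pm\theta j}$ we have $|(\mathcal Ky)_j|\le Cj^{d-2}(\omega+\omega^2+\mu/j)y_j$. For $\omega\ge1/R$, \eqref{trial} then shows that $1/\alpha$ and $1/\beta$ equal $e^\theta+\bigO(N(1+\omega^2)/R)$, which gives \eqref{hom}. For $\omega<1/R$, use that $\alpha$ and $\beta$ are at most $1$ and decrease in $\omega$.

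Summing the equation for $f^{\rm in}$ over $A$ gives $\omega^2\sum_{j\le n}j^{d-1}f^{\rm in}_j\le w_n(1-\alpha)$. Since $u_\omega$ is increasing and at most $\alpha$, we obtain
\[
\|u_\omega\|_1\le C\min\big(R,(1-\alpha)\omega^{-2}\big)\le N\varphi/\omega .
\]
Also $\langle u_\omega,\Omega^{-1}u_\omega\rangle\le\|u_\omega\|_1^2\max_{j\in A}(\Omega^{-1})_{jj}$. Next, $\Omega_{AA}\le(K_{AA})^{1/2}$, so
\[
\langle u_\omega,\Omega u_\omega\rangle\le\int\lambda^{-3/2}d\mathfrak s_A=\frac4\pi\int_0^\infty\|u_{\omega'}\|_2^2\,d\omega'\le\frac4\pi\int_0^\infty\|u_{\omega'}\|_1\,d\omega'\le N .
\]
For $\omega\ge1$ we use instead $\langle u_\omega,\Omega u_\omega\rangle\le\|\Omega\|\,\|u_\omega\|_1^2$.
\end{proof}

\begin{lemma}\label{A2}
Let $I_\nu$ and $K_\nu$ be the modified Bessel functions, and put
\[
\mathfrak a(z)=\frac{zI_\nu'(z)}{I_\nu(z)}-\nu_0,\qquad\mathfrak b(z)=\nu_0-\frac{zK_\nu'(z)}{K_\nu(z)} .
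\]
There is $\kappa=\kappa(\mu_0)>0$ such that, for parameters in \eqref{adm} with $\nu\le R$ and for $0<z\le R$,
\[
\big|R(1-\alpha(z/R))-\mathfrak a(z)\big|+\big|R(1-\beta(z/R))-\mathfrak b(z)\big|\le N(z+z^{-1})^CR^{-\kappa}.
\]
\end{lemma}
\begin{proof}
Let $\omega=z/R$ and $\kappa=\sqrt{1+\mu_0}-1<1$, so that $\nu-\nu_0\ge\kappa$ when $\mu>0$. We apply \eqref{trial} with $y(r)=r^{-\nu_0}I_\nu(\omega r)$ and with $y(r)=r^{-\nu_0}K_\nu(\omega r)$. Both functions solve $(r^{d-1}y')'=r^{d-1}(\omega^2+\mu r^{-2})y$. By Taylor's formula, for $j\ge2$,
\[
|(\mathcal Ky)_j|\le C\sum_{k=1}^4j^{d-5+k}\sup_{|r-j|\le1}|y^{(k)}(r)| .
\]
We use the standard bounds $\nu\le xI_\nu'(x)/I_\nu(x)\le\nu+x$ and $x\le-xK_\nu'(x)/K_\nu(x)\le1+\nu+x$. Together with the differential equation, they give $|y^{(k)}|\le N(\omega+r^{-1})^ky$ for $k\le4$.

For the first function, we claim that
\[
|(\mathcal Ky)_j|\le N(1+z)^4j^{d-5}(j/R)^\kappa y_n,\qquad1\le j\le n .
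\]
If $\mu>0$, this holds because $y(r)/r^\kappa$ is increasing. If $\mu=0$, then $y$ is a multiple of $\int_{-1}^1e^{\omega rx}(1-x^2)^{\nu-1/2}dx$, so that $|y^{(k)}|\le\omega^ky$, and the claim holds again. In both cases $j=1$ is checked directly from the definition of $\mathcal K$. The first sum in \eqref{trial} is therefore at most $N(1+z)^4R^{-1-\kappa}$.

For the second function, $|(\mathcal Ky)_j|\le N(1+z)^4R^{-4}j^{d-1}e^{-\omega(j-n)}y_{n+1}$ for $j>n$. So the second sum in \eqref{trial} is at most $N(z+z^{-1})^CR^{-3}$. Finally, the two ratios in \eqref{trial} equal $1+\mathfrak a(z)/R$ and $1+\mathfrak b(z)/R$, up to errors $N(1+z)^2R^{-2}$.
\end{proof}

\end{document}
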